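\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\power}{\mathscr{P}}
\newcommand{\rest}{{\restriction}}
\newcommand{\sub}{\subseteq}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ITP}{\mathsf{ITP}}
\newcommand{\NSP}{\mathsf{NSP}}

\begin{document}

\title[The super tree property below $\aleph_{\omega_1}$]{The super tree property at all regular cardinals between $\aleph_1$ and $\aleph_{\omega_1}$}
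\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from supercompact cardinals, we construct a model in which the super tree property, $\ITP$, holds at every regular $\kappa$ with $\aleph_1<\kappa<\aleph_{\omega_1}$. This solves the problem of extending $\ITP$ from the $\aleph_n$'s to $\aleph_{\omega+1}$ and beyond.

The main tool is a pair of preservation theorems for an iteration of closed forcings which is interleaved with a long Cohen forcing. As an application, we show that $\ITP$ does not imply the narrow system property.
\end{abstract}

\keywords{Super tree property; Cohen forcing; term forcing; narrow systems}
\subjclass[2020]{03E35, 03E55}
\maketitle

\tableofcontents

\section{Introduction}

How many consecutive cardinals can share the combinatorial properties of a supercompact cardinal? An inaccessible $\kappa$ is supercompact exactly when it has the \emph{super tree property}, $\ITP(\kappa)$, and strongly compact exactly when it has the weaker \emph{strong tree property}. Weiss \cite{Weiss} showed that $\ITP(\aleph_2)$ is consistent. Since then it has been a standing problem to obtain these principles at all regular cardinals in longer and longer intervals starting at $\aleph_2$. The main results are these:

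\begin{itemize}
\item Fontanella \cite{F1} and Unger \cite{U2} obtained $\ITP$ at all $\aleph_n$ with $2\le n<\omega$.
\item Fontanella \cite{F2} obtained the strong tree property at $\aleph_{\omega+1}$, and Hachtman and Sinapova \cite{HS} obtained $\ITP$ there.
\item Adkisson \cite{A1} obtained the strong tree property at all regular cardinals in $[\aleph_2,\aleph_{\omega+1}]$, and $\ITP$ at all regular cardinals in $[\aleph_4,\aleph_{\omega+1}]$. See \cite{A2} for results on many successors of singular cardinals.
\end{itemize}

As far as we know, it was open whether $\ITP$ can hold at all regular cardinals in $[\aleph_2,\aleph_{\omega+1}]$, and whether even the strong tree property can hold at all regular cardinals in $[\aleph_2,\aleph_{\omega+2}]$. We prove the following (see Corollary \ref{cor:main}).

\medskip

\textbf{Theorem.} {\it If there are $\beth_\omega^+$ many supercompact cardinals, then in some forcing extension $\ITP(\kappa)$ holds for every regular $\kappa$ with $\aleph_1<\kappa<\aleph_{\omega_1}$.}

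\medskip

For comparison, the longest interval in the literature for the ordinary tree property is $[\aleph_2,\aleph_{\omega^2+3}]$, due to Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{Long}. Golshani and Hayut \cite{GH} treat any countable initial segment of the successors of singular cardinals. The interval in \cite{Long} contains a strong limit cardinal. Ours does not, since $2^\omega\ge\aleph_{\omega_1}$ in our model.

Let us indicate where the difficulty lies. A Mitchell-style collapse \cite{M} is a projection of the product of a Cohen forcing and a closed term forcing. It is relatively easy to find branches in the extension by the product, but the smaller model may miss them. Suppose, for example, that we add $\lambda$ Cohen reals and then a Cohen subset $C$ of $\lambda$. Any two names for $C\cap\beta$ agree below a finite condition. So for all but finitely many $\xi<\beta$ they agree on whether $\xi$ would be in $C$ if the $\xi$-th Cohen bit were flipped. This gives a thin list on $\lambda$ whose natural branch is computed from the term generic. Since $\ITP(\kappa)$ speaks about all $\lambda\ge\kappa$, such lists threaten every smaller cardinal as well.

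One step in our solution parallels an idea of Honzik, Lambie-Hanson and Stejskalov\'a \cite{HLS}, who proved that guessing models survive the addition of any number of Cohen sets. They collect small Cohen conditions which witness local facts about a name, and pass to a \emph{root}, every extension of which is compatible with almost all the witnesses. The set is then read off from its name in the smaller model. We use a root to move branches down from the product to the iteration (Lemma \ref{lm:root}). For this we must be able to take unions of infinitely many witnesses, while the Cohen forcing must still add reals. We achieve both by using conditions of size less than the singular cardinal $\beth_\omega$.

Section \ref{sec:forcing} defines the forcing. Section \ref{sec:pres} contains the two preservation theorems, and Section \ref{sec:itp} derives the main result from them. In Section \ref{sec:appl} we show that the narrow system property fails in our model. Section \ref{sec:open} lists some questions.

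\subsection{Preliminaries}

Let $\kappa$ be regular and $\lambda\ge\kappa$. A \emph{list} is a sequence $d=\la d_x\mid x\in\power_\kappa(\lambda)\ra$ with $d_x\sub x$. It is \emph{thin} if $|\{d_y\cap x\mid y\supseteq x\}|<\kappa$ for club many $x$. A set $b\sub\lambda$ is an \emph{ineffable branch} if $\{x\mid d_x=b\cap x\}$ is stationary. Equivalently, for each $F:[\lambda]^{<\omega}\to\power_\kappa(\lambda)$ there is $x$ with $d_x=b\cap x$ which is \emph{closed under $F$}, i.e.\ $F(e)\sub x$ for all finite $e\sub x$. The principle $\ITP(\kappa)$ says that for all $\lambda\ge\kappa$, every thin list has an ineffable branch.

For a family of sets $Y$, let $Y|x=\{s\cap x\mid s\in Y\}$. The \emph{levels} of a thin list $d$ are the sets
$$L_x=\{s\sub x\mid d_y\cap x=s\text{ for cofinally many }y\}.$$
They have size less than $\kappa$, and $L_y|x\sub L_x$ for $x\sub y$. By thinness and the regularity of $\kappa$,
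\begin{equation}\label{eq:levels}
\text{for each $x$ there is $x'\supseteq x$ such that $d_y\cap x\in L_x$ for all $y\supseteq x'$.}
\end{equation}

\begin{definition}
Let $W$ be an inner model. A set $b\sub\lambda$ is \emph{$\kappa$-thin over $W$} if there is a sequence $\la L_x\mid x\in I\ra\in W$ such that $I$ is cofinal in $\power_\kappa(\lambda)^W$, and for all $x\in I$ we have $|L_x|^W<\kappa$ and $b\cap x\in L_x$.
\end{definition}

The choice of the cofinal set $I\in W$ does not matter. We call a forcing \emph{$\kappa$-closed} if decreasing sequences of length less than $\kappa$ have lower bounds. It has the \emph{$\kappa$-approximation property} if it adds no new set of ordinals all of whose intersections with ground model sets of size less than $\kappa$ are in the ground model.

\begin{Fact}\label{f:basic}
\begin{enumerate}[(i)]
\item (Easton) If $\R$ is $\kappa$-cc and $\U$ is $\kappa$-closed, then $\R$ is $\kappa$-cc in $V[\U]$, and every sequence of ordinals of length less than $\kappa$ in $V[\R\times\U]$ lies in $V[\R]$.
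\item (See \cite{U3}) If $\R\times\R$ is ccc, then $\R$ has the $\omega_1$-approximation property.
\item (See \cite{U2}) Suppose $\omega<\kappa\le2^\omega$, $\kappa$ is regular, $\R$ is ccc and $\U$ is $\omega_1$-closed. If $b\in V[\R\times\U]$ is $\kappa$-thin over $V[\R]$, then $b\in V[\R]$.
\item (Hamkins \cite{H2}) A nontrivial forcing of size at most $\omega_1$ followed by an $\omega_2$-closed forcing has the $\omega_2$-approximation property.
\end{enumerate}
\end{Fact}

We also use the following standard observation. If $\R$ is $\kappa$-cc, $\kappa$ is regular and $\la p_\xi\mid\xi<\kappa\ra$ is a sequence of conditions, then some condition forces that $p_\xi$ is in the generic filter for unboundedly many $\xi$.

\section{The forcing}\label{sec:forcing}

\subsection{Cohen forcing at a singular cardinal}

Let $\theta=\beth_\omega$. For a set $X$, let $\A(X)$ consist of the partial functions from $X$ to $2$ of size less than $\theta$, ordered by reverse inclusion. It is always computed in the ground model $V$. A product of two such forcings is again of this form.

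\begin{lemma}\label{lm:cohen}
\begin{enumerate}[(i)]
\item $\A(X)$ is $\theta^+$-cc, both in $V$ and after any $\theta^+$-closed forcing.
\item $\A(\theta)$ makes $\theta$ countable. Hence $\A(\kappa)$ forces $2^\omega\ge\kappa$ for each cardinal $\kappa>\theta$.
\item Suppose $\T$ is $\theta^+$-closed and $\mathcal D$ is a family of at most $\theta$ open subsets of $\A(X)\times\T$ which are dense below $(a_0,t_0)$. Then there is $t\le t_0$ such that $\{a\mid(a,t)\in D\}$ is dense below $a_0$ for all $D\in\mathcal D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Among any $\beth_{n+1}^+$ conditions of size at most $\beth_n$, two are compatible by the $\Delta$-system lemma.

(ii). Choose disjoint sets $X_n\sub\theta$ of size $\beth_{n+1}$. Choose surjections $h_n:2^{X_n}\to\beth_n$ which are invariant under changes on at most $\beth_n$ coordinates. If $g$ is the generic function, then each $g\rest X_n$ is in $V$, and by density $n\mapsto h_n(g\rest X_n)$ is onto $\theta$. The forcing $\A(\kappa)$ adds $\kappa$ many subsets of $\theta$.

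(iii). For each $D$ in turn, build a maximal antichain below $a_0$ while decreasing the second coordinate. By (i), this takes fewer than $\theta^+$ steps.
\end{proof}

\subsection{The iteration and its term orders}

Fix a continuous increasing sequence $\la\kappa_i\mid i<\theta^+\ra$, with supremum $\Lambda$, such that $\kappa_0=\theta^+$, $\kappa_{i+1}=\kappa_i^+$ for limit $i$, and $\kappa_{i+1}$ is supercompact for all other $i$. After a preparation which starts above $\theta^+$, we may assume that each of these supercompact cardinals $\kappa$ is indestructible under $\kappa$-directed closed forcing \cite{L,Apter}. Fix a Laver function $\ell_\kappa:\kappa\to V_\kappa$ for each of them.

Let $S$ consist of $\kappa_0$ and the supercompact cardinals on the sequence. If $i$ is a limit ordinal, then $\nu=\kappa_i$ is a strong limit cardinal and $2^\nu=\nu^+$ by Solovay's theorem. Moreover $\mathrm{cf}(\nu)<\theta$, because $\theta$ is singular.

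The iteration below is in the style of Mitchell \cite{M}, with Laver functions used as in \cite{Ab,CF}.

\begin{definition}
We define $\T_\delta$, $\P_\delta$ for $\delta\le\Lambda$, and $\P_\beta$-names $\dot\Q_\beta$ for $\beta<\Lambda$, by recursion.
\begin{enumerate}[(1)]
\item $\T_\delta$ consists of the functions $t$ on $\delta$ such that $t(\beta)$ is a $\P_\beta$-name for an element of $\dot\Q_\beta$, and for each $i$, $t$ is nontrivial at fewer than $\kappa_i$ points of $[\kappa_i,\kappa_{i+1})$. Names which are forced to be equal are identified. We set $t\le t'$ if $\Vdash_{\P_\beta}t(\beta)\le t'(\beta)$ for all $\beta$.
\item $\P_\delta$ is the set $\A(\delta)\times\T_\delta$, where $(a,t)\le(a',t')$ if $a\supseteq a'$ and $(a\rest\beta,t\rest\beta)\Vdash_{\P_\beta}t(\beta)\le t'(\beta)$ for all $\beta$.
\item Suppose $\kappa_i<\beta<\kappa_{i+1}=\kappa$ and $\kappa$ is supercompact. If $\beta$ is inaccessible and $\ell_\kappa(\beta)$ is a $\P_\beta$-name for a $\kappa_i$-directed closed forcing, then $\dot\Q_\beta=\ell_\kappa(\beta)$. If $\beta=\kappa_i+\theta$, then $\dot\Q_\beta$ names $\mathrm{Add}(\kappa_i,1)$. In all other cases $\dot\Q_\beta$ is trivial.
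\end{enumerate}
Let $\P=\P_\Lambda$, $\T=\T_\Lambda$ and $\A=\A(\Lambda)$.
\end{definition}

The subscript ${\ge}\alpha$ denotes restriction to $[\alpha,\Lambda)$. The poset $\T$ is a product, so $\T=\T_\alpha\times\T_{\ge\alpha}$. If $\kappa_i$ is regular, then $\T_{\ge\kappa_i}$ is $\kappa_i$-directed closed. If $\kappa\in S$, then $\T_\kappa$ has size at most $\kappa$, and it is $\kappa$-cc by the $\Delta$-system lemma.

We need several orders on the set $\A\times\T$. The product order is denoted by $\le_*$. For $\alpha\le\Lambda$, let $(a,t)\le_\alpha(a',t')$ if $a\supseteq a'$ and for all $\beta$,
$$(a\rest\min(\alpha,\beta),\,t\rest\beta)\Vdash_{\P_\beta}t(\beta)\le t'(\beta).$$
Thus $\le_*$ implies $\le_\alpha$, which implies $\le_\Lambda$, the order $\le$ of $\P$. We write $p\equiv q$ if $p\le q\le p$ in $\P$.

\begin{lemma}\label{lm:mix}
Suppose $\la t_\xi\mid\xi<\eta\ra$ is decreasing in $\T$, $0<\eta<\kappa_0$, and $(a,s)\le_\alpha(a,t_\xi)$ for all $\xi$. Then the sequence has a lower bound $t\in\T$ such that $(a,t)$ and $(a,s)$ are $\le_\alpha$-equivalent.
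\end{lemma}

\begin{proof}
Let $t(\beta)$ name $s(\beta)$ if this is a lower bound of the $t_\xi(\beta)$, and some other lower bound if it is not. The support of $t$ is contained in the union of the supports of $s$ and the $t_\xi$. By induction on $\beta$, the conditions $(a\rest\min(\alpha,\beta),t\rest\beta)$ and $(a\rest\min(\alpha,\beta),s\rest\beta)$ are equivalent and force $t(\beta)=s(\beta)$.
\end{proof}

The case $\eta=1$ shows that the identity is a projection from $\le_*$ to $\le_\alpha$, and from $\le_\alpha$ to $\le$. From now on, $A\times K$ is generic for the product $\A\times\T$, and $G$ is the induced $\P$-generic filter. Our final model is
$$W=V[G]\sub V[A\times K].$$
Note that $A\in W$. For any $p\in G$, we can force over $W$ to get a generic filter for the product which contains $p$ and induces $G$. The same holds with $\le_\alpha$ in place of the product.

\begin{lemma}\label{lm:cover}
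Suppose $\kappa=\kappa_i$ is regular. Then $\kappa$ is regular in $V[A\times K]$, and every set of ordinals of size less than $\kappa$ in $V[A\times K]$ is covered by a set of size less than $\kappa$ in $V$. In $W$ we have $\kappa_i=\aleph_{1+i}$ for all $i$, and $\Lambda=\aleph_{\omega_1}$.
\end{lemma}

\begin{proof}
For $\kappa\in S$, apply Fact \ref{f:basic}(i) to the $\kappa$-cc forcing $\A\times\T_\kappa$ and the $\kappa$-closed forcing $\T_{\ge\kappa}$.

Suppose $\kappa=\nu^+$ with $\nu$ singular. If $\kappa$ were collapsed, its cofinality would be less than some element of $S\cap\nu$, contrary to the first case. A set of ordinals of size $\nu$ in $V[A\times K]$ is covered by one in $V[K]$. As $|\T_\kappa|\le\nu^+$, the latter is covered by a set of size $\nu^+$ in $V[K_{\ge\kappa}]$. Since $\nu^+$ stays regular, a proper initial segment of an enumeration of this set suffices, and such a segment lies in $V$.

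Finally, let $\kappa_{i+1}$ be supercompact. The Laver function ensures that $\dot\Q_\beta$ names $\mathrm{Col}(\kappa_i,\beta)$ for unboundedly many $\beta<\kappa_{i+1}$. Together with Lemma \ref{lm:cohen}(ii), this gives the last statement.
\end{proof}

For $\kappa_0\le\alpha<\Lambda$, let $\T^\alpha\in V[G_\alpha]$ be the set $\T_{\ge\alpha}$, ordered by $t\le t'$ if $p^\frown(\emptyset,t)\le p^\frown(\emptyset,t')$ in $\P$ for some $p\in G_\alpha$. Then $\le_\alpha$ is equivalent to $\P_\alpha*(\T^\alpha\times\A_{\ge\alpha})$. We write $K^\alpha$ for the induced $\T^\alpha$-generic filter, so $W\sub V[G_\alpha][K^\alpha][A_{\ge\alpha}]$.

\begin{lemma}\label{lm:factor}
Suppose $\kappa\in S$ and $\kappa\le\alpha<\Lambda$. Then $\T^\alpha$ is $\kappa$-directed closed in $V[G_\alpha]$, and every $\A(X)$ is ccc in $V[G_\alpha][K^\alpha]$.
\end{lemma}

\begin{proof}
Suppose $p$ forces that $\dot D\sub\T^\alpha$ is directed and has size less than $\kappa$. By Lemma \ref{lm:cover}, we may assume that $p$ forces $\dot D\sub D'$, where $D'\in V$ has size less than $\kappa$. Let $t(\beta)$ name a lower bound of $\{s(\beta)\mid s\in\dot D\}$ if there is one. The support of $t$ can be taken inside the union of the supports of the elements of $D'$, so $t\in\T_{\ge\alpha}$. By induction on $\beta$, the condition $p^\frown(\emptyset,t\rest\beta)$ forces that $(\emptyset,s\rest\beta)$ is in the generic filter for all $s\in\dot D$. Hence it forces that $\{s(\beta)\mid s\in\dot D\}$ is directed, and that $t(\beta)$ is a lower bound.

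For the second statement, $V[G_\alpha][K^\alpha]$ is contained in $V[K][A\rest\alpha]$. There $\A(X)$ is $\kappa_0$-cc, because $\A(\alpha)\times\A(X)$ is $\kappa_0$-cc in $V[K]$.
\end{proof}

The projection, covering and closure statements above hold, with the same proofs, for the initial segments of $\P$.

\section{Preservation of thin branches in the passage to the iteration}\label{sec:pres}

\subsection{Roots}

In this section $\Vdash$ refers to the product $\A\times\T$, and $\dot b$ is a name for a subset of an ordinal $\lambda$. A name for one of the projections is also viewed as a name for the product. For such a name, the two forcings agree on which conditions force $\gamma\in\dot b$ or $\gamma\notin\dot b$.

\begin{definition}
A condition $(a,t)$ \emph{splits} if there are $t^0,t^1\le t$ in $\T$ and $\gamma<\lambda$ such that
$$(a,t^0)\equiv(a,t^1),\qquad(a,t^0)\Vdash\gamma\in\dot b,\qquad(a,t^1)\Vdash\gamma\notin\dot b.$$
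\end{definition}

Splitting persists if we enlarge $a$ or weaken $t$. The condition $r$ in the next lemma plays the part of the root of the $\Delta$-system in \cite[Section 2.2]{HLS}. The $\Delta$-system lemma is not available at $\theta^+$, so we obtain $r$ from the chain condition.

\begin{lemma}\label{lm:root}
Suppose $(a_0,t_0)\Vdash\dot b\notin V[\dot G]$. Then there are $(r,t_1)\le_*(a_0,t_0)$ and an infinite cardinal $\chi<\theta$ with the following property. For every $(c,t)\le_*(r,t_1)$ there is $a\supseteq c$ such that $|a\setminus c|\le\chi$ and $(a,t)$ splits.
\end{lemma}

\begin{proof}
We first show that for every $t\le t_0$ there is $a\supseteq a_0$ such that $(a,t)$ splits. Let $(a_0,t)\in A\times K$, and let
$$b'=\{\gamma\mid\text{there is $(a,s)\in G$ with $s\le t$ in $\T$ and }(a,s)\Vdash\gamma\in\dot b\}.$$
Then $b\sub b'$ and $b'\in W$, so there is $\gamma\in b'\setminus b$. Hence $G$ contains conditions $(a^0,s^0)$ and $(a^1,s^1)$, with $s^0,s^1\le t$, which force $\gamma\in\dot b$ and $\gamma\notin\dot b$ respectively. Let $(a,s)\in G$ extend both, with $a\supseteq a_0$. Lemma \ref{lm:mix} gives $t^0\le s^0$ and $t^1\le s^1$ with $(a,t^0)\equiv(a,s)\equiv(a,t^1)$. So $(a,t)$ splits.

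Let $D_n$ be the set of all $(c,t)$ such that $c$ is incompatible with every $a$ of size at most $\beth_n$ for which $(a,t)$ splits. This set is open in the product. If the lemma fails, then every $D_n$ is dense below $(a_0,t_0)$. Let $t\le t_0$ be given by Lemma \ref{lm:cohen}(iii) for these sets. Choose $a\supseteq a_0$ such that $(a,t)$ splits, and $n$ such that $|a|\le\beth_n$. Then there is $c\supseteq a$ with $(c,t)\in D_n$, which is absurd.
\end{proof}

\subsection{A preservation theorem for successors of regular cardinals}

\begin{theorem}\label{th:reg}
Let $\kappa\in S$ be supercompact. If $b\in V[G_\kappa][K^\kappa][A_{\ge\kappa}]$ is $\kappa$-thin over $W$, then $b\in W$.
\end{theorem}

\begin{proof}
Let $\dot b$ be a name for the order $\le_\kappa$, let $\dot L$ be a $\P$-name, and let $I=\power_\kappa(\lambda)^V$. Suppose $(a_0,t_0)$ forces that $\dot b\notin V[\dot G]$ and that $\la\dot L_x\mid x\in I\ra$ witnesses that $\dot b$ is $\kappa$-thin. Take $r,t_1,\chi$ from Lemma \ref{lm:root}.

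Work in $V$, and list $2^{<\omega}$ as $\la u_m\mid m<\omega\ra$ so that each sequence comes after its initial segments. We construct $t_u\in\T$ and $\gamma_u<\lambda$ for $u\in2^{<\omega}$, and a $\le_*$-decreasing sequence $\la(c_m,s_m)\mid m<\omega\ra$. We maintain that $(c_m,s_m)\le(c_m,t_u)$ for every $t_u$ defined before step $m$. Start with $c_0=r$ and $s_0=t_\emptyset=t_1$.

At step $m$, let $u=u_m$. By Lemma \ref{lm:mix} there is $t\le t_u$ with $(c_m,t)\equiv(c_m,s_m)$. Choose $c_{m+1}\supseteq c_m$ with $|c_{m+1}\setminus c_m|\le\chi$ such that $(c_{m+1},t)$ splits, and let $t_{u^\frown0}$, $t_{u^\frown1}$ and $\gamma_u$ witness this. By Lemma \ref{lm:mix} again, there is $s_{m+1}\le s_m$ with
$$(c_{m+1},s_{m+1})\equiv(c_{m+1},t_{u^\frown0})\equiv(c_{m+1},t_{u^\frown1}).$$

The union $c$ of the $c_m$ has size at most $|r|+\chi$, so it is a condition. Let $s$ be a lower bound of the $s_m$. Then $(c,s)\le(c,t_u)$ for all $u$. Let $x=\{\gamma_u\mid u\in2^{<\omega}\}\in I$.

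Given a $\P_\kappa$-name $\dot f$ for an element of $2^\omega$, define $t_{\dot f}\in\T$ as follows. Below $\kappa$ it agrees with $s$. For $\beta\ge\kappa$, the sequence $\la t_{\dot f\rest n}(\beta)\mid n<\omega\ra$ is forced to be a decreasing sequence in $\dot\Q_\beta$. Let $t_{\dot f}(\beta)$ name $s(\beta)$ if this is a lower bound, and some other lower bound if it is not. As in Lemma \ref{lm:mix}, we have $(c,t_{\dot f})\equiv(c,s)$.

If $q\le_\kappa(c,t_{\dot f})$ and $q\rest\kappa$ forces $\dot f\rest n=u$, then $q\le_\kappa(c,t_u)$. So in the order $\le_\kappa$, the condition $(c,t_{\dot f})$ forces every $(c,t_{\dot f\rest n})$ into the generic filter. It therefore forces that $\dot b\cap x\in\dot L_x$, and that for all $n$,
$$\gamma_{\dot f\rest n}\in\dot b\text{ if and only if }\dot f(n)=0.$$

Now let $G$ contain $(c,s)$. Then $G$ contains all the conditions $(c,t_{\dot f})$. Hence for each $f\in2^\omega\cap V[G_\kappa]$ there is $y_f\in L_x$ such that for all $n$, $\gamma_{f\rest n}\in y_f$ if and only if $f(n)=0$. The set $y_f$ determines $f$. Since $V[G_\kappa]$ has at least $\kappa$ reals, $|L_x|\ge\kappa$ in $W$. This is a contradiction.
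\end{proof}

\subsection{A preservation theorem for successors of singular cardinals}

\begin{theorem}\label{th:sing}
Let $\nu$ be a singular cardinal on the sequence $\la\kappa_i\mid i<\theta^+\ra$. If $b\in V[A\times K]$ is $\nu^+$-thin over $W$, then $b\in W$.
\end{theorem}

\begin{proof}
Let $\tau=\mathrm{cf}^V(\nu)<\theta$, and let $\la\rho_i\mid i<\tau\ra\in V$ be an increasing sequence of supercompact elements of $S$ with supremum $\nu$.

The plan is to build a tree of splitting conditions as before, this time of height $\tau$ and with $\rho_i$ successors at each node of level $i$. The forcing is not closed enough to put a single condition of $\P$ below the whole tree. We therefore work in $V[K]$, and let the filter $K$ take the place of the condition $s$ in the previous proof.

Let $I=\power_{\nu^+}(\lambda)^V$ and let $\dot L$ be a $\P$-name. Suppose $(a_0,t_0)$ forces that $\dot b\notin V[\dot G]$ and that $\la\dot L_x\mid x\in I\ra$ witnesses that $\dot b$ is $\nu^+$-thin.

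\begin{claim}\label{cl:lower}
After strengthening $t_0$, the following holds for all $i<\tau$ and all generic filters $A\times K$ containing $(a_0,t_0)$. If $(a,t)\le_*(a_0,t_0)$ forces $\gamma\in\dot b$, $(a,t)\in G$ and $t_{\ge\rho_i}\in K_{\ge\rho_i}$, then $\gamma\in b$.
\end{claim}

\begin{proof}
Let $\R_i=\P_{\rho_i}\times\A_{\ge\rho_i}\times\T_{\ge\rho_i}$. It is a projection of $\A\times\T$, and its extension $W_i$ contains $W$. The model $V[A\times K]$ is an extension of $W_i$ by a forcing of size at most $\rho_i$. If this forcing adds $b$ as a new set, pick for each condition which forces this an ordinal whose membership it does not decide. Cover these ordinals by some $x\in I$. Then $b\cap x\notin W_i$, contrary to thinness. So $b\in W_i$.

By Lemma \ref{lm:cohen}(iii), and by mixing names along maximal antichains of $\A$, we can strengthen $t_0$ so that $(a_0,t_0)\Vdash\dot b=\dot b_i$ for all $i<\tau$, where $\dot b_i$ is an $\R_i$-name. A condition $(a,t)$ as in the claim forces $\gamma\in\dot b_i$ in $\R_i$, and it belongs to the $\R_i$-generic filter.
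\end{proof}

Take $r,t_1,\chi$ from Lemma \ref{lm:root}, and work in $V[K]$, where $t_1\in K$. Call $(a,t)\le_*(r,t_1)$ \emph{admissible} if $(a,k)\le(a,t)$ for some $k\in K$. An admissible condition $(a,t)$ is in $G$ whenever $a\in A$.

\begin{claim}\label{cl:wide}
Let $(a,t)$ be admissible and let $i<\tau$. There are $a_\xi,t^0_\xi,t^1_\xi,\gamma_\xi$ for $\xi<\rho_i$ such that:
\begin{enumerate}[(a)]
\item $a_\xi\supseteq a$, $|a_\xi\setminus a|\le\chi$, and $t^0_\xi,t^1_\xi,\gamma_\xi$ witness that $(a_\xi,t)$ splits;
\item if $\zeta<\xi$, then $t^1_\xi\le t^0_\zeta$ on $[\rho_{i+1},\Lambda)$;
\item $(a_\xi,t^1_\xi)$ is admissible.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\rho=\rho_{i+1}$, and let $k\in K$ witness admissibility. We give a density argument in $V$. Let $k'\le k$, and choose $t'\le t$ with $(a,t')\equiv(a,k')$.

By recursion on $\xi<\rho$, choose $w_\xi\le t'$ which agrees with $t'$ below $\rho$, and which on $[\rho,\Lambda)$ is below $t^0_\zeta$ for all $\zeta<\xi$. Then apply Lemma \ref{lm:root} to $(a,w_\xi)$ to get $a_\xi$, and let $t^0_\xi,t^1_\xi,\gamma_\xi$ witness that $(a_\xi,w_\xi)$ splits. The recursion can be carried out because the $t^0_\xi$ decrease on $[\rho,\Lambda)$ and $\T_{\ge\rho}$ is $\rho$-closed. This gives (a) and (b) for all $\xi<\rho$.

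Let $k_\xi(\beta)$ name $t^0_\xi(\beta)$ if $t'(\beta)\le k'(\beta)$, and $k'(\beta)$ otherwise. Then $k_\xi\le k'$ in $\T$, and the $k_\xi$ decrease on $[\rho,\Lambda)$. Since $(a,k')\rest\beta$ forces $t'(\beta)\le k'(\beta)$, we have $(a,k_\xi)\le(a,t^0_\xi)$. Hence $(a_\xi,k_\xi)\le(a_\xi,t^1_\xi)$, and (c) holds whenever $k_\xi\in K$.

As $\T_\rho$ is $\rho$-cc, some $q\le k'\rest\rho$ forces that $k_\xi\rest\rho$ is in the generic filter for unboundedly many $\xi<\rho$. By the chain condition again, there is $\eta<\rho$ such that $q$ forces the first $\rho_i$ of these $\xi$ to lie below $\eta$. So $q\cup(k_\eta)_{\ge\rho}$ extends $k'$ and forces $k_\xi\in\dot K$ for at least $\rho_i$ many $\xi$. We keep these $\xi$ and reindex.
\end{proof}

We now define admissible conditions $(a_u,t_u)$ for $u\in\prod_{i'<i}\rho_{i'}$ and $i\le\tau$, which are $\le_*$-decreasing along branches. The root is $(r,t_1)$. The immediate successors of a node of length $i$ are the conditions $(a_\xi,t^1_\xi)$ which Claim \ref{cl:wide} provides for this node and $i$.

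At a node $u$ of limit length, the sequence of earlier conditions is in $V$. Let $a_u$ be the union of their first coordinates; it has size at most $|r|+\chi+\tau<\theta$. Choose $k\in K$ below witnesses to the admissibility of all the earlier conditions. Lemma \ref{lm:mix} gives a lower bound $t_u$ of their second coordinates with $(a_u,t_u)\equiv(a_u,k)$.

The forcing $\T$ adds no $\tau$-sequences and $\nu$ is a strong limit in $V$. So there are at most $\nu$ nodes of length less than $\tau$, and at least $\nu^+$ nodes of length $\tau$. Let $x\in I$ contain all the ordinals $\gamma_\xi$ used in the construction. By the chain condition of $\A$, we can choose $A$ generic over $V[K]$ so that $a_f\in A$ for $\nu^+$ many $f$ of length $\tau$.

For each such $f$ we have $(a_f,t_f)\in G$. So, in a further extension, there is a generic filter $A\times K_f$ which contains $(a_f,t_f)$ and induces $G$. In $V[A\times K]$, choose $y_f\in L_x$ which is the value of $\dot b\cap x$ under some filter of this kind.

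Suppose two such sequences $f,g$ first differ at $i$, with $f(i)=\zeta<\xi=g(i)$. Consider the objects chosen at the node $f\rest i$. Since $(a_\zeta,t^1_\zeta)\in A\times K_f$, we have $\gamma_\zeta\notin y_f$. On the other hand, $(a_\zeta,t^0_\zeta)\equiv(a_\zeta,t^1_\zeta)$ is in $G$. By (b), the restriction of $t^0_\zeta$ to $[\rho_{i+1},\Lambda)$ is in the corresponding part of $K_g$. So $\gamma_\zeta\in y_g$ by Claim \ref{cl:lower}.

Thus $L_x$ has at least $\nu^+$ elements in $V[A\times K]$, where $\nu^+$ is still a cardinal. This is a contradiction.
\end{proof}

\section{The super tree property in the final model}\label{sec:itp}

It remains to find ineffable branches in the larger models.

\subsection{Successors of regular cardinals}

Here we use a lifting argument of the kind found in \cite{F1,U2}.

\begin{theorem}\label{th:itpreg}
If $\kappa\in S$ is supercompact, then $\ITP(\kappa)$ holds in $W$.
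\end{theorem}

\begin{proof}
Let $d\in W$ be a thin list on $\power_\kappa(\lambda)$ with levels $L_x$. Let $V_1=V[G_\kappa][K^\kappa]$ and $V_2=V_1[A_{\ge\kappa}]$. Take $\Theta$ much larger than $\lambda$ and $|\P|$. In $V$, choose a $\Theta$-supercompactness embedding $j:V\to M$ with critical point $\kappa$ such that $j(\ell_\kappa)(\kappa)$ is a name for $\T^\kappa$.

By Lemma \ref{lm:factor}, the first $\kappa+1$ stages of $j(\P_\kappa)$ are equivalent to $\P_\kappa*\T^\kappa$. By the same lemma in $M$, the rest of $j(\P_\kappa)$ is a projection of $\U\times\A((\kappa,j(\kappa)))$. Here $\U$ is $\omega_1$-closed in $M[G_\kappa][K^\kappa]$, and hence in $V_1$.

Let $X=(\kappa,j(\Lambda))\setminus j[\Lambda]$, and let $U\times A^+$ be $\U\times\A(X)$-generic over $V_2$. From it we obtain a $j(\P_\kappa)$-generic filter $H$ extending $G_\kappa*K^\kappa$, and a $j(\A_{\ge\kappa})$-generic filter $A^*$ containing $j[A_{\ge\kappa}]$. Lift $j$ to $j:V[G_\kappa]\to M[H]$.

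In $M[H]$, the set $j[K^\kappa]$ is a directed subset of $j(\T^\kappa)$ of size less than $j(\kappa)$. Force below a lower bound to get $K^*$, and lift again to
$$j:V_2\to M[H][K^*][A^*].$$
Let $b=\{\gamma<\lambda\mid j(\gamma)\in j(d)_{j[\lambda]}\}$. For $x\in\power_\kappa(\lambda)^W$ we have $j(x)=j[x]$ and $j(L_x)=j[L_x]$. So $b\cap x\in L_x$ by (\ref{eq:levels}).

We now remove the generic filters one at a time.
\begin{itemize}
\item By Fact \ref{f:basic}(i) in $M[H]$, we have $b\in M[H][A^*]\sub V_2[U][A^+]$.
\item By Lemma \ref{lm:factor} and Fact \ref{f:basic}(i), the square of $\A(X)$ is ccc in $V_2[U]$. Every countable subset of $\lambda$ in $V_2[U]$ lies in $V_2$, so it is covered by an element of $\power_\kappa(\lambda)^V$. Hence $b\in V_2[U]$ by Fact \ref{f:basic}(ii).
\item Since $2^\omega\ge\kappa$ in $V_1$, Fact \ref{f:basic}(iii) gives $b\in V_2$.
\item By Theorem \ref{th:reg}, $b\in W$.
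\end{itemize}

If $F:[\lambda]^{<\omega}\to\power_\kappa(\lambda)$ is in $W$, then $j[\lambda]$ is closed under $j(F)$, and $j(d)_{j[\lambda]}=j(b)\cap j[\lambda]$. By elementarity, $b$ is an ineffable branch of $d$ in $W$.
\end{proof}

\subsection{Successors of singular cardinals}

Fix $\nu$, $\tau$ and $\la\rho_i\mid i<\tau\ra$ as in Theorem \ref{th:sing} and its proof. Fix $\lambda\ge\nu^+$, and let $I=\power_{\nu^+}(\lambda)^V$ and $V^*=V[A\times K]$. In $V^*$, any $\nu$ elements of $I$ have an upper bound in $I$.

We follow the two-step scheme of Magidor and Shelah \cite{MS}, in the form used for $\ITP$ in \cite{HS}. One embedding narrows the levels, and a second one finds branches. In our first step the narrow sets are arbitrary small subsets of the levels, and they are found by an argument about ultrafilters.

A \emph{tame extension} of $V^*$ is an extension by $\U\times\A(X)$, where $\U\in V[K]$ is $\kappa_0$-closed in $V[K]$. In a tame extension, any $\theta$ elements of $I$ still have an upper bound in $I$.

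\begin{lemma}\label{lm:emb}
Suppose $\mu=\kappa_i\in S$ and $\kappa=\kappa_{i+1}<\nu$. In some tame extension there is an elementary $j:V^*\to N$ with critical point $\kappa$ such that $\bigcup j[I]\in j(I)$. Moreover, in this extension every set of fewer than $\mu$ elements of $V^*$ is covered by a set of size less than $\mu$ in $V^*$.
\end{lemma}

\begin{proof}
The cardinal $\kappa$ is supercompact in $V[K_{\ge\kappa}]$. Let $j$ be an $|I|$-supercompactness embedding of this model. There $I$ is closed under unions of fewer than $\kappa$ elements, so $\bigcup j[I]\in j(I)$.

We have $j(\T_\kappa)=\T_\kappa\times\U$, where $\U$ is $\mu$-closed in $V[K_{\ge\kappa}]$. As $\T_\kappa$ adds no $\theta$-sequences, $\U$ is $\kappa_0$-closed in $V[K]$. Also $j(\A)\cong\A\times\A(j(\Lambda)\setminus j[\Lambda])$, with $\A$ embedded by $j$. So $j$ lifts to $V^*$ in a tame extension.

This extension is obtained from $V[K_{\ge\kappa}]$ by the product of a $\mu$-closed forcing and the $\mu$-cc forcing $\T_\mu\times j(\A)$. The last statement follows from Fact \ref{f:basic}(i), applied to names for the elements of $V^*$.
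\end{proof}

In the next two results, $\la L_x\mid x\in I\ra\in V^*$ satisfies $L_x\sub\power(x)$, $|L_x|\le\nu$, and $L_y|x\sub L_x$ for $x\sub y$. Sizes of sets from $V^*$ are computed in $V^*$.

\begin{lemma}\label{lm:narrow}
Suppose that in a tame extension there are ultrafilters $\mathcal U_x$ on $\power(L_x)\cap V^*$, for $x\in I$, such that:
\begin{enumerate}[(a)]
\item $\mathcal U_x$ is closed under intersections of $\tau$-sequences which lie in $V^*$;
\item if $x\sub y$ and $Y\in\mathcal U_y$, then $Y|x\in\mathcal U_x$.
\end{enumerate}
Then there are $\rho<\nu$ and a sequence $\la Y_x\mid x\in I\ra\in V^*$ with $Y_x\in\mathcal U_x$ and $|Y_x|\le\rho$.
\end{lemma}

\begin{proof}
By (a), for each $x$ there is a least $i<\tau$ such that $\mathcal U_x$ has an element of size at most $\rho_i$. By (b), this $i$ is a monotone function of $x$. It is bounded, because any $\tau$ elements of $I$ have an upper bound. Discarding an initial segment of the $\rho_i$, we may assume that it is always $0$.

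Work in $V[K]$, and write the remaining forcing as $\U\times\A'$, where $\A'=\A\times\A(X)$. Suppose $p_0=(u_0,c_0)$ forces all of the above, and forces that the conclusion fails. Fix $\A$-names $\dot e_x$ for injections of $L_x$ into $\nu$. For $Z\sub\nu$, let $[Z]_x$ denote $\dot e_x^{-1}[Z]$. By the chain condition, every small subset of $L_x$ in $V^*$ is contained in some $[Z]_x$ with $Z\in V[K]$, and if the subset has size at most $\rho_i$, then so can $Z$.

Let $p\le p_0$ and $i<\tau$. There is $x=x(p,i)\in I$ such that $p$ does not force $[Z]_x\in\dot{\mathcal U}_x$ for any $Z$ of size at most $\rho_i$, since otherwise $p$ would force the conclusion. So by recursion on $\xi<\rho_i^+$ we can choose $p_\xi\le p$ and pairwise disjoint $Z_\xi\sub\nu$ of size at most $\rho_0$ such that $p_\xi\Vdash[Z_\xi]_x\in\dot{\mathcal U}_x$.

For a large regular $\Theta$, take an increasing sequence $\la N_i\mid i<\tau\ra$ of elementary submodels of $H(\Theta)$ which contain all the objects fixed so far. We require that $|N_i|=\rho_{i+1}$, that $\rho_{i+1}+1\sub N_i$, and that $N_i$ is closed under $\theta$-sequences. This is possible because $\rho_{i+1}^\theta=\rho_{i+1}$ in $V[K]$. Let $y\in I$ include every element of $I\cap\bigcup_iN_i$.

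\begin{claim}
Every $p\le p_0$ in $N_i$ has an extension in $N_i$ which forces $[\rho_i]_y\notin\dot{\mathcal U}_y$.
\end{claim}

\begin{proof}
We have $x=x(p,i)\sub y$. There is $Z$ of size at most $\rho_i$ such that $\A$ forces $[\rho_i]_y|x\sub[Z]_x$. Choose $\xi<\rho_i^+$ with $Z_\xi\cap Z=\emptyset$. Then $p_\xi\in N_i$, and it is as required by (b).
\end{proof}

Given $u\le u_0$ in $N_i$, apply the claim repeatedly to build a maximal antichain of $\A'$ below $c_0$, while decreasing the first coordinate. This takes fewer than $\kappa_0$ steps, and by the closure of $N_i$ each step can be taken inside $N_i$. We obtain $u'\le u$ in $N_i$ such that $(u',c_0)\Vdash[\rho_i]_y\notin\dot{\mathcal U}_y$.

Do this for all $i<\tau$ in turn, taking lower bounds in $N_i$ at limit stages $i$, and take a lower bound at the end. The resulting condition forces $[\rho_i]_y\notin\dot{\mathcal U}_y$ for all $i<\tau$. These sets cover $L_y$, so this contradicts (a).
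\end{proof}

The following consequence is a version for lists of branch lemmas from \cite{MS,U1}.

\begin{corollary}\label{cor:branch}
If $b\sub\lambda$ lies in a tame extension and $b\cap x\in L_x$ for all $x\in I$, then $b\in V^*$.
\end{corollary}

\begin{proof}
Suppose not, and apply Lemma \ref{lm:narrow} to the principal ultrafilters given by $b$. Working in $V^*$, we get a condition $p$ which forces $\dot b\notin V^*$, and an infinite $\rho<\nu$ such that for each $x$, the set $B_x$ of possible values of $\dot b\cap x$ below $p$ has size at most $\rho$.

Build an increasing sequence $\la x_\xi\mid\xi\le\rho^+\ra$ in $I$ such that every element of $B_{x_\xi}$ has at least two extensions in $B_{x_{\xi+1}}$. Let $z=x_{\rho^+}$ and fix $s\in B_z$. For each $\xi<\rho^+$, some element of $B_z$ agrees with $s$ on $x_\xi$ but not on $x_{\xi+1}$. So $|B_z|>\rho$, a contradiction.
\end{proof}

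\begin{theorem}\label{th:itpsing}
$\ITP(\nu^+)$ holds in $W$.
\end{theorem}

\begin{proof}
Let $d\in W$ be a thin list on $\power_{\nu^+}(\lambda)$ with levels $L_x$. Let $j$ be given by Lemma \ref{lm:emb} for $\mu=\kappa_0$. Put $x^*=\bigcup j[I]$ and $d^*=j(d)_{x^*}$. By (\ref{eq:levels}), $d^*\cap j(x)\in j(L_x)$ for all $x\in I$. The ultrafilters
$$\mathcal U_x=\{Y\in\power(L_x)\cap V^*\mid d^*\cap j(x)\in j(Y)\}$$
satisfy the assumptions of Lemma \ref{lm:narrow}. Let $\rho$ and $Y=\la Y_x\mid x\in I\ra$ be as in its conclusion.

\begin{claim}
In $V^*$ there are $B\sub\power(\lambda)$ of size less than $\nu$ and $x_0\in I$ such that for every $x\supseteq x_0$ in $I$ there is $y\supseteq x$ in $I$ with $Y_x\cap(Y_y|x)\sub B|x$.
\end{claim}

\begin{proof}
Choose a supercompact $\mu\in S$ with $\rho<\mu<\nu$. Let $k$ be the embedding given by Lemma \ref{lm:emb} for $\mu$, in a separate tame extension, and let $z=\bigcup k[I]$. Then $k(Y)_z$ has at most $\rho$ elements, and $k(Y_x)=k[Y_x]$ for all $x$. For $t\in k(Y)_z$, let
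$$E_t=\{x\in I\mid t\cap k(x)\in k(Y_x)\},\qquad b_t=\{\gamma<\lambda\mid k(\gamma)\in t\}.$$
If $x\in E_t$, then $b_t\cap x\in Y_x$ and $t\cap k(x)=k(b_t\cap x)$. Hence if $E_t$ is cofinal in $I$, then $b_t\cap x\in L_x$ for all $x$, and $b_t\in V^*$ by Corollary \ref{cor:branch}.

By the covering statement in Lemma \ref{lm:emb}, some $B\in V^*$ of size less than $\mu$ contains all these $b_t$. For the same reason there is $x_0\in I$ such that $x_0\sub x\in E_t$ can happen only when $E_t$ is cofinal. For $x\supseteq x_0$ we then have $k(Y_x)\cap(k(Y)_z|k(x))\sub k(B|x)$. The claim follows by elementarity.
\end{proof}

The sets $Y_x\cap(Y_y|x)$ belong to $\mathcal U_x$. So $d^*\cap j(x)\in j(B)|j(x)$ for all $x\supseteq x_0$. Enlarge $x_0$ so that distinct elements of $B$ differ on it. Then a single $b^*\in j(B)$ agrees with $d^*$ on every $j(x)$, and so $d^*=b^*\cap x^*$.

Suppose that for each $b\in B$ there is $F_b:[\lambda]^{<\omega}\to I$ in $V^*$ such that no $x\in I$ closed under $F_b$ satisfies $d_x=b\cap x$. Choose $F:[\lambda]^{<\omega}\to I$ in $V^*$ with $F_b(e)\sub F(e)$ for all $b$ and $e$. For each $x\in I$, the values of $F$ on the finite subsets of $x$ have an upper bound in $I$. It follows that $x^*$ is closed under $j(F)$. Now $b^*$ and $x^*$ contradict the elementarity of $j$.

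So some $b\in B$ has no such $F_b$. In particular $d_y=b\cap y$ for cofinally many $y\in I$, and thus $b\cap x\in L_x$ for all $x$ by (\ref{eq:levels}). By Theorem \ref{th:sing}, $b\in W$. Since $I$ is cofinal in $\power_{\nu^+}(\lambda)^W$, the set $b$ is an ineffable branch of $d$ in $W$.
\end{proof}

\begin{corollary}\label{cor:main}
In $W$, $\ITP(\kappa)$ holds for every regular $\kappa$ with $\aleph_1<\kappa<\aleph_{\omega_1}$.
\end{corollary}

\begin{proof}
By Lemma \ref{lm:cover}, these cardinals are exactly the $\kappa_{i+1}$ for $i<\theta^+$. Use Theorem \ref{th:itpsing} if $i$ is a limit ordinal, and Theorem \ref{th:itpreg} otherwise.
\end{proof}

\section{An application}\label{sec:appl}

Let $\mu$ be regular. Consider a sequence $\la S_\xi\mid\xi<\mu\ra$, where $S_\xi$ is a subset of the $\xi$-th level of some tree, such that for $\xi<\zeta$ some element of $S_\xi$ lies below some element of $S_\zeta$. If $|S_\xi|\le\chi$ for all $\xi$ and $\chi^+<\mu$, this is a special case of a \emph{narrow system}. The \emph{narrow system property} $\NSP(\mu)$ of Lambie-Hanson \cite{LH1} implies that some chain of the tree meets unboundedly many $S_\xi$.

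Lambie-Hanson \cite{LH2} studies a two-cardinal version of this property as a possible route from the strong tree property to the Singular Cardinal Hypothesis. As noted in \cite{A3}, it held in all the known models of the strong tree property. Our counterexample consists of names for the initial segments of a generic set, coded in the manner of \cite[Section 2.2]{HLS}. The argument is related to Hamkins's superdestructibility theorem \cite{H1}.

\begin{theorem}
In $W$, for every regular $\mu$ with $\aleph_3\le\mu<\aleph_{\omega_1}$, $\ITP(\mu)$ holds and $\NSP(\mu)$ fails.
\end{theorem}

\begin{proof}
Let $\alpha=\mu+\theta$ and $V'=V[G_\mu]$. Then $V[G_\alpha]=V'[A']$, where $A'$ is generic for $\A'=\A([\mu,\alpha))$. As $|\A'|<\kappa_1$, this forcing has size at most $\omega_1$ in $V'$. Let $C:\mu\to2$ be the Cohen function added at stage $\alpha$.

In $W$, choose for each $\xi<\mu$ an $\A'$-name $\dot C_\xi\in V'$ for $C\rest\xi$. For $a\in A'$ let
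$$\sigma(a,\xi)=\{(c,\gamma,e)\in\A'\times\xi\times2\mid c\supseteq a\text{ and }c\Vdash\dot C_\xi(\gamma)=e\}\in V'.$$
Let $S_\xi=\{\sigma(a,\xi)\mid a\in A'\}$, with the tree order given by restriction in the second coordinate. If $\xi<\zeta$, then some $a\in A'$ forces $\dot C_\zeta\rest\xi=\dot C_\xi$, and then $\sigma(a,\xi)$ is a restriction of $\sigma(a,\zeta)$. So this is a narrow system with $\chi=\omega_1$.

Suppose that $\sigma\in W$ restricts to an element of $S_\xi$ for unboundedly many $\xi$. Then the intersection of $\sigma$ with any set bounded in the second coordinate can be computed from an element of $V'$. Recall that $W\sub V'[A'][K^\alpha][A_{\ge\alpha}]$. By Lemma \ref{lm:factor} and Fact \ref{f:basic}(ii), $\sigma\in V'[A'][K^\alpha]$. By Lemma \ref{lm:factor} and Fact \ref{f:basic}(iv), $\sigma\in V'$. But $C(\gamma)=e$ if and only if $(c,\gamma,e)\in\sigma$ for some $c\in A'$. So $C\in V'[A']$, contrary to genericity.
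\end{proof}

\section{Open questions}\label{sec:open}

\begin{enumerate}[(1)]
\item Can $\ITP$ hold at every regular cardinal in $[\aleph_2,\aleph_{\omega_1+1}]$? The proof of Theorem \ref{th:sing} takes unions of $\mathrm{cf}(\nu)$ many Cohen conditions, and so it requires $\mathrm{cf}(\nu)<\theta$.

\medskip

\item Can $\ITP$ hold at every regular cardinal in $[\aleph_2,\nu^{++}]$ for a singular strong limit cardinal $\nu$? The Singular Cardinal Hypothesis would then fail above a cardinal with the super tree property, and it is not known whether this is possible (see \cite{A3}).

\medskip

\item Can there be stationarily many $\omega_1$-guessing models of size $\aleph_n$ for all $1\le n<\omega$ simultaneously? Our preservation theorems count the elements of a level, so they apply only to thin lists.
\end{enumerate}

\end{document}
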